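\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,longtable}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Non-regular prehomogeneous vector spaces]{The $p$-adic functional equation for non-regular prehomogeneous vector spaces}
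\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a relative invariant of a reductive prehomogeneous vector space. When the Hessian of $\log f$ is degenerate, the Fourier transform of a complex power of $f$ is carried by the closure of an orbit of positive codimension in the dual space. This was proved by Gyoja over the real and complex numbers and by Denef and Gyoja over finite fields of large characteristic. We prove the corresponding functional equation over every finite extension of $\QQ_p$, with no hypothesis on $f$, on $p$, or on the singular orbits. The proof is a global-to-local argument. It rests on a summation formula for a new transform, obtained by composing the Fourier transform with a second, fiberwise Fourier transform.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a finite extension of $\QQ_p$, let $G$ be a connected reductive group over $F$, and let $V$ be a representation of $G$ with a dense orbit $V^\circ$. Let $f=f_1^{m_1}\cdots f_r^{m_r}$ be a nonconstant relatively invariant polynomial on $V$, written as a product of powers of distinct irreducible polynomials. The dual space $V^\vee$ has relative invariants $f_a^\vee$ and $f^\vee$ whose characters are inverse to those of $f_a$ and $f$. Put $V_f:=\{f\neq0\}$. The image of
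$$
d\log f:V_f\longrightarrow V^\vee
$$
is a single $G$-orbit $B^\vee$. One calls $f$ \textbf{regular} if $B^\vee$ is open. We are mainly interested in the case where it is not.

Let $B_1^\vee,\dots,B_l^\vee$ be the $G(F)$-orbits in $B^\vee(F)$, and let $\Omega_j\subset V_f(F)$ be the inverse image of $B_j^\vee$. The Hessian of $\log f$ determines an invariant measure $d\xi$ on $B^\vee(F)$ (see \S\ref{sec:local}). For a tuple $\chi=(\chi_1,\dots,\chi_r)$ of quasi-characters of $F^\times$ and Schwartz functions $\Phi\in\cS(V(F))$, $\Psi\in\cS(V^\vee(F))$, set
\begin{align}\label{zeta}
\begin{split}
Z_j(\Phi,\chi)&:=\int_{\Omega_j}\Phi(x)\prod_a\chi_a(f_a(x))\,dx,\\
Z_i^\vee(\Psi,\chi)&:=\int_{B_i^\vee}\Psi(\xi)\prod_a\chi_a(f_a^\vee(\xi))\,d\xi.
\end{split}
\end{align}
The tuples $\chi$ form a disjoint union of complex tori. On each torus these integrals converge on an open set and extend to rational functions. Fix a nontrivial character $\psi$ of $F$ and put $\widehat\Phi(\xi):=\int_{V(F)}\Phi(x)\psi(\langle x,\xi\rangle)dx$. Our main result is the following:

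\begin{thm}\label{thm:main}
There is an invertible $l\times l$ matrix $(\Gamma_{ij}(\chi))$ of rational functions such that for all $\Phi\in\cS(V(F))$
$$
Z_i^\vee(\widehat\Phi,\chi^{-1})=\sum_{j=1}^l\Gamma_{ij}(\chi)Z_j(\Phi,\chi).
$$
\end{thm}

\begin{cor}\label{cor:main}
Let $\omega$ be a quasi-character of $F^\times$. As a meromorphic family of distributions in $s$, the Fourier transform of $\omega(f)|f|^s$ is a linear combination of the distributions $\omega(f^\vee)^{-1}|f^\vee|^{-s}d\xi$ on the orbits $B_i^\vee$. In particular it is supported in the closure of $B^\vee(F)$.
\end{cor}

Statements of this shape are called the fundamental theorem of prehomogeneous vector spaces. For regular $f$ the Archimedean theorem is due to M.~Sato (see \cite{SS}). Over $p$-adic fields Igusa \cite{Ig} proved it for regular spaces with finitely many orbits, and F.~Sato \cite{Sa} treated several variables under conditions on the singular orbits. Cluckers and Herremans \cite{CH} proved a version modulo powers of a large prime, again for regular $f$. Gyoja \cite{Gy} removed the regularity assumption over $\RR$ and $\CC$, and Denef and Gyoja \cite{DG} removed it over finite fields of large characteristic. Their tools are $D$-modules and $\ell$-adic sheaves, which do not apply to $p$-adic distributions. As far as we know, the non-regular $p$-adic case has remained open. Theorem \ref{thm:main} settles it. We do not compute the matrix $\Gamma$.

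The method of \cite{Ig,Sa} is to show that there are few relatively invariant distributions. In the non-regular case this is not enough, even if the number of orbits is finite. Take a regular space $V_1$ and let $\mathrm{SL}_n$ act on the second factor of $V=V_1\oplus F^n$. Both the Dirac measure and the Haar measure on $F^n$ are invariant, so equivariance alone does not determine the support of the Fourier transform.

We argue globally instead. The use of Poisson summation to study $p$-adic Fourier transforms of invariant distributions goes back to Waldspurger \cite{Wa}. Kazhdan and Polishchuk \cite{KP} extended it to stable distributions on a class of representations containing certain regular prehomogeneous spaces. We use the method in the form given by Getz and Hsu \cite{GH}: a transform is shown to preserve the kernel of an integration map, with test functions at auxiliary places removing the boundary terms. It cannot be applied directly to the Fourier transform here. If $f$ is not regular, every neighborhood of $B^\vee$ meets all the orbits on which $f^\vee\ne0$, and the global integrals attached to those orbits may diverge.

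\subsection{The transform $\cG$}
The set $\{f^\vee\ne0\}$ is a vector bundle over $B^\vee$, and the dual bundle is $V_f$. Following the Fourier transform by the inverse Fourier transform along the fibers, we obtain a $G(F)$-equivariant operator $\cG$ from $\cS(V(F))$ to functions on $V_f(F)$. It satisfies a summation formula of its own, and in that formula both sides can be confined to the open orbit.

Let $h$ be a relative invariant divisible by $f$, with irreducible factors $h_a$. Let $\cI(h)$ be the space of $G(F)$-invariant locally constant functions on $V_h(F)$. A \textbf{positive weight} for $h$ is a function $\chi(x)=\prod_a\chi_a(h_a(x))$, where the $\chi_a$ are quasi-characters of $F^\times$ with $|\chi_a|=|\cdot|^{t_a}$ and $t_a>0$. For $c\in\cI(h)$ write
\begin{align}\label{Z}
Z(\varphi,c,\chi,s):=\int_{V_h(F)}\varphi(x)c(x)\chi(x)|f(x)|^sdx.
\end{align}
For $\varphi=\Phi\in\cS(V(F))$ this is a rational function of $q^{-s}$, where $q$ is the order of the residue field. For $\varphi=\cG\Phi$ it converges when $\re(s)\ll0$.

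\begin{thm}\label{thm:G}
Let $\chi$ be a positive weight for $h$ and let $c\in\cI(h)$. There are finitely many $c_j\in\cI(h)$, and functions $\gamma_j$ on a left half-plane, such that for every $\Phi\in\cS(V(F))$ and $\re(s)\ll0$
$$
Z(\cG\Phi,c,\chi,s)=\sum_j\gamma_j(s)Z(\Phi,c_j,\chi,s).
$$
\end{thm}

Theorem \ref{thm:main} follows from the case $h=f$. The second invariant $h$ is needed for an induction on $\dim V$. The global argument handles characteristic functions of what we call elliptic open orbits. All other cases descend to a Levi subgroup, by means of cocharacters that come either from the failure of ellipticity or from Kempf's theory of instability.

\subsection{Outline}
The geometry is collected in \S\ref{sec:orbits}. In \S\ref{sec:local} we define $\cG$ and construct test functions. The global-to-local argument is given in \S\ref{sec:sum}, assuming a convergence statement that is proved in \S\ref{sec:AC}. In \S\ref{sec:descent} we show that $\cG$ commutes with descent. Theorems \ref{thm:G} and \ref{thm:main} are proved in \S\ref{sec:FE}. A list of symbols follows the last section.

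\section{Relative invariants and orbits}\label{sec:orbits}

In this section the ground field $E$ is any field of characteristic zero, except in \S\ref{ssec:rational}. Relative invariants are nonzero polynomials. They are homogeneous and are determined up to a scalar by their characters. The irreducible ones correspond to the components of $V-V^\circ$ of codimension one, and their characters are independent \cite[\S4]{SK}. We call a relative invariant $h$ \textbf{full} if $V_h-V^\circ$ has codimension at least $2$.

Let $G^1$ be the simply connected cover of the derived group of $G$, and let
$$
\nu:V\longrightarrow V/\!/G^1
$$
be the quotient map. Since $G^1$ has no characters, $\nu$ separates generic $G^1$-orbits. By homogeneity the fibers of $\nu|_{V^\circ}$ are therefore the $G^1$-orbits in $V^\circ$, and $\nu(V^\circ)$ is a torsor under a quotient torus $\cT$ of $G$.

\subsection{The closed orbit}
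\begin{thm}[{Gyoja \cite[\S1, especially Theorem 1.18]{Gy}}]\label{thm:Gy}
Each of $V_f$ and $V^\vee_{f^\vee}$ contains a unique closed orbit, denoted $B=B_f$ and $B^\vee$. The maps $d\log f$ and $d\log f^\vee$ have images $B^\vee$ and $B$, and restrict to mutually inverse isomorphisms $\iota:B\to B^\vee$ and $\iota^{-1}$. For $b\in B$ put
$$
T_b:=T_bB,\qquad N_b:=(T_{\iota b}B^\vee)^\perp\subset V,\qquad N_b^\vee:=T_b^\perp\subset V^\vee.
$$
The maps $(b,n)\mapsto b+n$ and $(b,\eta)\mapsto\iota b+\eta$ are isomorphisms from the vector bundles $N$ and $N^\vee$ onto $V_f$ and $V^\vee_{f^\vee}$. The bundle projections to $B$ are $\beta=\beta_f:=\iota^{-1}\circ d\log f$ and $\beta^\vee:=d\log f^\vee$.\qed
\end{thm}

These objects are canonical, so they are defined over $E$. The theorem shows that $V=T_b\oplus N_b$. Let $\pr_b:V\to N_b$ be the projection. The spaces $N_b$ and $N_b^\vee$ are dual, and the Hessian of $\log f$ restricts to a nondegenerate form $Q_b$ on $T_b$.

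By uniqueness, $B$ and $B^\vee$ are stable under scalars. Hence $b\in T_b$ and $\langle N_b,\iota b\rangle=0$, and $f$ and $f^\vee$ are constant on the fibers of $\beta$ and $\beta^\vee$. The invariant functions $f_a(b)f_a^\vee(\iota b)$ and $f(b)f^\vee(\iota b)$ on $B$ are nonzero constants, and we normalize them to be $1$. For nonzero scalars $a,a'$ the map
\begin{align}\label{sigma}
\sigma_{a,a'}(b+n):=ab+a'n
\end{align}
is an automorphism of $V_f$ commuting with $G$.

\subsection{Rational orbits}\label{ssec:rational}
Here $E=F$. A homogeneous space of a linear group over $F$ has finitely many rational orbits, and these are open \cite[\S\S3.1, 6.4]{PR}. Fix an embedding $F\to\CC$. We call a variety \textbf{$2$-connected} if its space of complex points is connected and has trivial $\pi_1$ and $\pi_2$. An example is the complement of a closed subset of codimension at least $2$ in an affine space.

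\begin{lem}\label{lem:transitive}
If $W$ is a $2$-connected homogeneous space of a linear algebraic group $H$ over $F$, then $H(F)$ has at most one orbit on $W(F)$.
\end{lem}

\begin{proof}
We may assume that $H$ is connected. Let $H'$ be the semidirect product of the unipotent radical of $H$ with the simply connected cover of the derived group of a Levi subgroup. Over $\CC$ the quotient $W/H'$ is a torus, and $W\to W/H'$ is a fibration with connected fibers. As $\pi_1(W)=1$, the group $H'$ is transitive.

Let $S\leq H'$ be the stabilizer of a rational point. The homotopy sequence shows that $S(\CC)$ is connected and simply connected. Thus $S$ is an extension of a simply connected semisimple group by a unipotent group, and $H^1(F,S)=1$ by Kneser's theorem \cite[Theorem 6.4]{PR}.
\end{proof}

\begin{lem}\label{lem:I}
Let $h$ be a nonconstant relative invariant.
\begin{enumerate}
\item The elements of $\cI(h)$ are the pullbacks under $\beta_h$ of the $G(F)$-invariant functions on $B_h(F)$.
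\item If $h$ is full, restriction identifies $\cI(h)$ with the space of $G(F)$-invariant functions on $V^\circ(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
The maps $\sigma_{1,a}$ attached to $h$ permute the finitely many orbits in $V^\circ(F)$, so one with $|a|<1$ preserves them all. For $c\in\cI(h)$ and $x\in V^\circ(F)$ we get $c(x)=c(\sigma_{1,a}^nx)=c(\beta_hx)$ for large $n$. This proves (1), since $V^\circ(F)$ is dense.

If $h$ is full, the fiber of $V^\circ\to B_h$ over $b$ is a $2$-connected homogeneous space of the stabilizer of $b$. Thus (2) follows from (1) and Lemma \ref{lem:transitive}.
\end{proof}

\subsection{\'Etale cocharacters}\label{ssec:etale}
A cocharacter $\lambda$ of $G$ grades $V$, $V^\vee$ and $\fg:=\mathrm{Lie}\,G$. We use the notation $V^0$, $V^{>0}$, $V^{\geq0}$, and so on, and write $y^0$ for the component of $y$ in $V^0$. Let $P=LU$ be the parabolic subgroup with Lie algebra $\fg^{\geq0}$, where $L$ is the centralizer of $\lambda$. There is a proper map
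$$
\pi:\widetilde V:=G\times^PV^{\geq0}\longrightarrow V,\qquad[g,y]\longmapsto gy.
$$

We call $\lambda$ \textbf{\'etale} if the map $\fg^{<0}\to V^{<0}$, $A\mapsto Ay$, is bijective for some $y\in V^0$. Its determinant $J(y)$ is then a relative invariant of $L$ on $V^0$. By triangularity, the Jacobian of $\pi$ at $[1,y]$ is $J(y^0)$. It follows that $\pi^{-1}(V^\circ)$ is a single $G$-orbit, finite and \'etale over $V^\circ$, and that $L$ has a dense orbit in $V^0$.

Set
\begin{align}\label{rho}
\rho(\lambda):=\tr(\lambda|V^{<0})-\tr(\lambda|\fg^{<0}).
\end{align}

\begin{lem}\label{lem:rho}
If $V^{\geq0}$ meets $V^\circ$ then $\rho(\lambda)\geq0$, with equality only if $\lambda$ is \'etale.
\end{lem}

\begin{proof}
Let $x\in V^{\geq0}\cap V^\circ$. Since $\fg x=V$ and $\fg^{\geq0}x\subset V^{\geq0}$, there are vectors $A_1,\dots,A_n\in\fg^{<0}$, of weights $w_1,\dots,w_n$, such that the $A_ix$ form a basis of $V/V^{\geq0}$. The determinant $D(y):=\det(A_1y,\dots,A_ny)$, taken in $V/V^{\geq0}$, is a nonzero polynomial on $V^{\geq0}$. It satisfies $D(\lambda(t)y)=t^eD(y)$ with $e=\tr(\lambda|V^{<0})-\sum w_i$. Hence $\rho(\lambda)\geq e\geq0$. If $\rho(\lambda)=0$, then the $A_i$ span $\fg^{<0}$ and $D(x^0)=D(x)\neq0$.
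\end{proof}

We call $x\in V^\circ(E)$ \textbf{elliptic} if $x\notin V^{\geq0}$ for every nontrivial \'etale cocharacter of $G^1$ defined over $E$. Equivalently, none of the corresponding finite schemes $\pi^{-1}(x)$ has an $E$-point. This condition is $G(E)$-invariant. A point that is elliptic over an extension of $E$ is elliptic over $E$.

\begin{lem}\label{lem:Kempf}
If $h$ is not full, there is an \'etale cocharacter $\lambda$ of $G$, defined over $E$, such that $h|_{V^0}\neq0$, $V^0\neq V$, and $\pi$ is birational.
\end{lem}

\begin{proof}
Choose an irreducible relative invariant $h'$ not dividing $h$, and let $\phi'$ be its character. Choose $x\in V^\circ(E)$. Let $(\cdot,\cdot)$ be the trace form on $\fg$ of a faithful representation over $E$. It gives a norm on cocharacters.

Apply Kempf's theorem \cite[Theorems 3.4 and 4.2]{Ke} to the point $x$ of the affine variety $V_h$ and the closed subscheme $\{h'=0\}$. It says that, among the nontrivial $\lambda$ for which $\lim_{t\to0}\lambda(t)x$ exists in $V_h$, the ratio $\langle\phi',\lambda\rangle/\|\lambda\|$ has a positive maximum. Moreover all maximizers define the same parabolic subgroup, and one of them is defined over $E$. Let $\lambda$ be such a maximizer. Then $h|_{V^0}\neq0$, and $V^0\neq V$ because $\langle\phi',\lambda\rangle>0$.

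If $gx\in V^{\geq0}$, then $g^{-1}\lambda g$ is also a maximizer, so $g\in P$. Thus $\pi^{-1}(x)$ is a point and $\pi$ is birational. In particular $\dim\fg^{<0}=\dim V^{<0}$.

It remains to show that $A\mapsto Ax^0$ is injective on $\fg^{<0}$; compare \cite{RR}. Suppose that $Ax^0=0$ with $A\neq0$ of weight $-n<0$. By the graded Jacobson--Morozov theorem there is an $\mathfrak{sl}_2$-triple $(A,\mu,A')$ with $[\mu,A]=2A$, where $\mu$ is a cocharacter of $G^1$ commuting with $\lambda$. Since $Ax^0=0$, only nonnegative $\mu$-weights occur in $x^0$. So for large $M$ the limit of $x$ under $M\lambda+\mu$ exists in $V_h$. We have $\langle\phi',\mu\rangle=0$ and
$$
(\lambda,\mu)=([\lambda,A],A')=-n(A,A')=-\tfrac n2(\mu,\mu)<0.
$$
Hence $\|M\lambda+\mu\|<M\|\lambda\|$ for large $M$, contradicting maximality.
\end{proof}

\section{Local integrals}\label{sec:local}

Changing $\psi$ dilates $\widehat\Phi$, and dilations permute the $B_i^\vee$. So in proving the results of the introduction we are free to choose $\psi$. (For Theorem \ref{thm:G}, a change of $\psi$ replaces $\cG\Phi$ by a constant multiple of $\cG\Phi\circ\sigma_{a,1}$. This is harmless: $\sigma_{a,1}$ commutes with $G$, so it rescales $dx$ and each $h_a$ and preserves $\cI(h)$.) We fix a nontrivial character of $\QQ\backslash\A_\QQ$ and obtain all additive characters from it by composing with traces.

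\subsection{The definition of $\cG$}
For the moment let $F$ be any local field of characteristic zero. Let $d_bu$ be the measure on $T_b(F)$ that is self-dual with respect to $Q_b$. These measures define an invariant measure $db$ on $B(F)$, and $d\xi$ is its image under $\iota$. Define $d_bn$ on $N_b(F)$ by $dx=d_bu\,d_bn$. For $\Phi\in\cS(V(F))$, $b\in B(F)$ and $n\in N_b(F)$, set
\begin{align}\label{G}
\cG\Phi(b+n):=\int_{T_b(F)}\Phi(n+u)\psi(\langle u,\iota b\rangle)\,d_bu.
\end{align}
The operator $\cG$ commutes with translation by $G(F)$. For $\eta\in N_b^\vee(F)$ we have $\langle n+u,\iota b+\eta\rangle=\langle u,\iota b\rangle+\langle n,\eta\rangle$, and therefore
\begin{align}\label{fiberwise}
\widehat\Phi(\iota b+\eta)=\int_{N_b(F)}\cG\Phi(b+n)\psi(\langle n,\eta\rangle)\,d_bn.
\end{align}
In particular $\cG$ is injective.

\begin{lem}\label{lem:surj}
Every $\varphi\in C_c^\infty(V_f(F))$ equals $\cG\Phi$ for some $\Phi\in\cS(V(F))$ such that $\widehat\Phi$ vanishes on $\{f^\vee=0\}$.
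\end{lem}

\begin{proof}
Define $\widehat\Phi$ by \eqref{fiberwise} with $\varphi$ in place of $\cG\Phi$, and extend it by zero. It is smooth, it is Schwartz along the fibers of $\beta^\vee$, and its support lies over a compact subset of $B(F)$. On that support $|f^\vee|$ is bounded below. So the support is closed in $V^\vee(F)$, and in the Archimedean case the derivatives of $\beta^\vee$ grow polynomially on it. Thus $\widehat\Phi$ is a Schwartz function.
\end{proof}

In the rest of this section $F$ is $p$-adic.

\begin{lem}\label{lem:bound}
For $\Phi\in\cS(V(F))$ there are $C,M>0$ such that, whenever $\cG\Phi(x)\neq0$,
$$
|f(x)|\geq C^{-1},\qquad\|x\|\leq C|f(x)|^M,\qquad|\cG\Phi(x)|\leq C|f(x)|^M.
$$
\end{lem}

\begin{proof}
Write $x=b+n$. By \eqref{fiberwise} there is a $\xi$ in the support of $\widehat\Phi$ with $\beta^\vee(\xi)=b$. The first bound follows from $f(x)=f^\vee(\xi)^{-1}$.

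A regular function on $B$ pulls back under $\beta^\vee$ to a polynomial divided by a power of $f^\vee$. Its value at $b$ is therefore bounded by a power of $|f(x)|$. Apply this to the coordinates of $b$, of $\pr_b$, and of the Hessian of $\log f$. Since $n=\pr_b(y)$ for some $y$ in the support of $\Phi$, this bounds $\|x\|$. It also bounds the $d_bu$-volume of the intersection of $T_b(F)$ with a fixed lattice, and hence bounds \eqref{G}.
\end{proof}

\subsection{Zeta integrals}
By Lemma \ref{lem:bound}, $Z(\cG\Phi,c,\chi,s)$ converges absolutely for $\re(s)\ll0$, locally uniformly in the positive weight $\chi$.

The Jacobian of $(b,n)\mapsto b+n$ is a unit on each fiber, hence is constant on it. So $dx=db\,d_bn$ on $V_f(F)$. Take $h=f$ and put $\eta=0$ in \eqref{fiberwise}. We obtain
\begin{align}\label{dualzeta}
Z(\cG\Phi,1_{\Omega_i},\chi,s)=Z_i^\vee(\widehat\Phi,\chi_s^{-1}),\qquad\chi_s:=(\chi_a|\cdot|^{m_as})_a.
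\end{align}

Rational orbits are semialgebraic sets, and the restriction of a quasi-character to the units has finite order. Denef's rationality theorem \cite{De} for integrals of powers of absolute values of semialgebraic functions therefore applies to \eqref{zeta}, and to \eqref{Z} with $\varphi=\Phi$. These integrals are rational functions of all the quasi-characters involved.

\subsection{Orbital integrals}
Dividing the volume form of $V$ by an invariant form on $\nu(V^\circ)$, we obtain invariant volume forms on the $G^1$-orbits in $V^\circ$. For $x\in V^\circ(F)$ put
\begin{align}\label{orbital}
I(x,\varphi):=\int_{G^1(F)x}\varphi.
\end{align}
Suppose that $\varphi$ is $\Phi$ or $\cG\Phi$. Then $\varphi$ is fixed by an open subgroup of $G(F)$, and it is integrable on each level set of $|f|$ in $V_f(F)$. By Fubini's theorem, \eqref{orbital} converges absolutely for every $x$ and is locally constant in $x$.

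The next lemma provides test functions for which $\Phi$ and $\cG\Phi$ are both under control.

\begin{lem}\label{lem:packet}
Let $x\in V^\circ(F)$. There is a $\Phi\in C_c^\infty(G(F)x)$ such that the restriction of $\cG\Phi$ to the fiber $\nu^{-1}(\nu(x))$ is the characteristic function of a compact open neighborhood of $x$ in $G^1(F)x$.
\end{lem}

\begin{proof}
Choose a compact open subgroup $K\leq G(F)$ so small that $K':=\ker(K\to\cT(F))$ satisfies $K'x\subset G^1(F)x$. Choose a compact open subgroup $\mathcal U\leq F^\times$ such that $\sigma_{a,1}(Kx)=Kx$ for $a\in\mathcal U$. For $\tau\in F^\times$ put
$$
W:=\{y\in Kx:f(y)\in f(x)\mathcal U\},\qquad\Phi:=1_W\cdot\psi(-\tau f).
$$
Then $\Phi$ and $\cG\Phi$ are nonzero and $K'$-invariant.

Let $|\tau|\to\infty$. Partition $W$ into balls of radius comparable to $|\tau|^{-1/2}$, small enough that $\psi(-\tau f)$ is a constant times an additive character on each. Let $\Phi_y$ be the restriction of $\Phi$ to the ball centered at $y$. The support of $\widehat\Phi_y$ consists of points
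$$
\xi=\tau\,df(y)+O(|\tau|^{1/2})=\tau f(y)\big(d\log f(y)+o(1)\big).
$$
Suppose that $\cG\Phi_y(b+n)\neq0$. By \eqref{fiberwise}, $b=\beta^\vee(\xi)$ for such a $\xi$. As $\beta^\vee$ is homogeneous of degree $-1$, we have $\tau f(y)b=\beta(y)+o(1)$. The projection $\pr_b$ is unchanged when $b$ is scaled, so \eqref{G} gives $n=\pr_b(y+o(1))=y-\beta(y)+o(1)$. Hence
$$
\sigma_{\tau f(y),1}(b+n)=y+o(1)\in Kx.
$$
All of the estimates are uniform in $y$. By the choice of $\mathcal U$, it follows that $\cG\Phi$ is supported in $\sigma Kx$ for large $|\tau|$, where $\sigma:=\sigma_{\tau f(x),1}^{-1}$.

We can choose such a $\tau$ for which $\sigma$ preserves $G(F)x$. Pick $z$ with $\cG\Phi(z)\neq0$. The support of $\cG\Phi$ is contained in $Kz$, so it meets $\nu^{-1}(\nu(z))$ exactly in $K'z$. Moreover $K'z\subset G^1(F)z$, because $\sigma$ commutes with $G$ and $K'$ is normal in $K$. A multiple of a $G(F)$-translate of $\Phi$ has the required property.
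\end{proof}

\section{The summation formula}\label{sec:sum}

In this section we prove the following theorem, assuming Proposition \ref{prop:AC}:

\begin{thm}\label{thm:kernel}
Let $\Phi\in\cS(V(F))$. If $I(z,\Phi)=0$ for all $z\in V^\circ(F)$, then $I(x,\cG\Phi)=0$ for all elliptic $x\in V^\circ(F)$.
\end{thm}

The global input is the following identity.

\begin{prop}\label{prop:sum}
Suppose that $G$, $V$ and $f$ are defined over a number field $k$. Let $\otimes_u\Phi_u\in\cS(V(\A_k))$, and assume that some $\widehat\Phi_u$ vanishes on $\{f^\vee=0\}$. Then
$$
\sum_{z\in V(k)}\prod_u\Phi_u(z)=\sum_{b\in B(k)}\sum_{n\in N_b(k)}\prod_u\cG\Phi_u(b+n).
$$
\end{prop}

\begin{proof}
By Poisson summation on $V$ and Theorem \ref{thm:Gy}, the left side is the sum of $\prod_u\widehat\Phi_u(\iota b+\eta)$ over $b\in B(k)$ and $\eta\in N_b^\vee(k)$. Since $Q_b$ is defined over $k$, the adelic measures on $T_b$ and $N_b$ are the Tamagawa measures. Now apply \eqref{fiberwise} and Poisson summation on each $N_b$.
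\end{proof}

We also need the unramified calculation. For almost all places $u$, the function $\varphi_u:=\cG1_{V(\OO_u)}$ satisfies
\begin{align}\label{unram}
\varphi_u(z)=0\ \text{ if }|f(z)|_u<1,\qquad\varphi_u(z)=1_{V(\OO_u)}(z)\ \text{ if }|f(z)|_u=1.
\end{align}
Indeed, Theorem \ref{thm:Gy} spreads out over $\OO_u$. If $\varphi_u(b+n)\neq0$, then $b=\beta^\vee(\xi)$ with $\xi$ integral, so $|f(b)|_u\geq1$. If equality holds, then $b\in B(\OO_u)$. For $b\in B(\OO_u)$ the decomposition $V=T_b\oplus N_b$ is integral and $Q_b$ is unimodular, and so \eqref{G} equals $1_{N_b(\OO_u)}(n)$.

\subsection{The global data}\label{ssec:data}
Fix $\Phi$ and $x$ as in Theorem \ref{thm:kernel}. Let $F_0$ be the algebraic closure of $\QQ$ in $F$.

The pair $(G,V)$ descends to $F_0$. To see this, realize it as the fiber at an $F$-point of a family over a smooth $F_0$-variety. A family of reductive groups with a representation is \'etale locally constant in characteristic zero, so the fibers at nearby $F$-points are isomorphic. Some of these points are $F_0$-points, because $F_0$ is henselian and dense in $F$. Up to a scalar, $f$ descends as well. By local constancy we may assume that $x\in V^\circ(F_0)$. Thus all of the data are defined over a number field $k_0$ that is dense in $F$.

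Let $S$ be the stabilizer of $x$ in $G^1$ and let $H$ be its identity component. Put
$$
X:=G^1x=G^1/S,\qquad Y:=G^1/H,
$$
and let $y_0$ be the base point of $Y$. Choose a totally imaginary finite Galois extension $K_0/k_0$ such that every geometric component of $S$ has a $K_0$-point and the Galois action on the algebraic fundamental group $\pi_1(H)$ factors through $\mathrm{Gal}(K_0/k_0)$. Replace $k_0$ by $K_0\cap F$. Then the place $v_0$ defined by $k_0\subset F$ has decomposition group $\mathrm{Gal}(K_0/k_0)$.

By Lang's theorem and Hensel's lemma, there is a finite set $\Sigma\not\ni v_0$ of places of $k_0$, containing the infinite ones, such that $S\to\pi_0(S)$ is surjective on points over every finite extension of $k_{0,u}$ for $u\notin\Sigma\cup\{v_0\}$.

Let $m$ be any positive multiple of $2[K_0:k_0]$. By weak approximation and Krasner's lemma there is a field extension $k/k_0$ of degree $m$ in which $v_0$ splits into places $v_1,\dots,v_m$, and whose completions above $\Sigma$ all contain $K_0$. It has the following properties:
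\begin{enumerate}
\item[(a)] $k$ is totally imaginary and $k_{v_i}=F$ for all $i$.
\item[(b)] Each $v_i$ has decomposition group $\mathrm{Gal}(kK_0/k)=\mathrm{Gal}(K_0/k_0)$.
\item[(c)] $S(k_u)\to\pi_0(S)(k_u)$ is surjective for all $u\nmid v_0$.
\end{enumerate}

We recall some Galois cohomology. By (a), $H^1(k,G^1)$ and all $H^1(k_u,G^1)$ are trivial \cite[Theorems 6.4 and 6.6]{PR}. So the $G^1(k)$-orbits in $Y(k)$ correspond to $H^1(k,H)$, and similarly over each $k_u$. Let $A$ be the torsion subgroup of the Galois coinvariants of $\pi_1(H)$. By (b), it is the same over $k_0$, $k$ and $F$.

By \cite[Theorem 1.2 and Proposition 2.6]{Ko1} there are canonical maps $H^1(k_u,H)\to A$, and a family of local classes, almost all trivial, is global exactly when its images have sum zero. At each $v_i$ this map is one and the same bijection $H^1(F,H)\to A$.

Finally, if $H$ has no nontrivial $k$-rational characters, then every inner twist $H'$ of $H$ satisfies
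\begin{align}\label{tamagawa}
\tau(H')\,|\ker^1(k,H')|=|A|,
\end{align}
where $\tau$ is the Tamagawa number and $\ker^1$ is the set of locally trivial classes \cite{San,Ko2}. If $H$ is not reductive, these facts follow by passing to its reductive quotient.

\subsection{Proof of Theorem \ref{thm:kernel}}
For $a\in A$ let $\theta(a)$ be the integral of the pullback of $\cG\Phi$ over the $G^1(F)$-orbit in $Y(F)$ indexed by $a$. It is a positive multiple of an orbital integral of $\cG\Phi$, and it does not depend on $m$. We must prove that $\theta(0)=0$.

\emph{Step 1: the test functions.} Every point of $X(F)$ that lifts to $Y(F)$ is elliptic. Indeed, for an \'etale cocharacter the cover $\pi^{-1}(X)\to X$ is finite and $G^1$-equivariant. As $H$ is connected, its pullback to $Y$ is $Y\times\pi^{-1}(x)$, and $\pi^{-1}(x)$ has no $F$-point.

By Lemma \ref{lem:packet} there is therefore a function $\Phi'$, supported on elliptic points, with two properties. On $\nu^{-1}(\nu(x))$ the function $\cG\Phi'$ is supported in the image of $Y(F)$, and on that image it has the same orbital integrals as $\cG\Phi$. Put
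$$
\Phi_{v_1}:=\Phi,\qquad\Phi_{v_2}=\dots=\Phi_{v_m}:=\Phi'.
$$

Let $\mathsf S$ be a finite set of places of $k$ containing the $v_i$ and the infinite places, outside of which \eqref{unram} holds and $x\in V_f(\OO_u)$. For $u\notin\mathsf S$ let $\Phi_u:=1_{V(\OO_u)}$. At the remaining places use Lemma \ref{lem:surj} to choose $\Phi_u$ so that $\cG\Phi_u$ is nonnegative, is positive at $x$, and has a small compact support that meets $\nu^{-1}(\nu(x))$ inside $G^1(k_u)x$. Write $\varphi:=\prod_u\cG\Phi_u$.

Suppose that $z\in V_f(k)$, $g\in G^1(\A_k)$ and $\varphi(g^{-1}z)\neq0$. By Lemma \ref{lem:bound} and \eqref{unram}, $f(z)^{-1}$ lies in a fixed fractional ideal. If the Archimedean supports are small enough, this forces $f(z)=f(x)$. The same two facts then show that the coordinates of $\nu(z)$ lie in a fixed fractional ideal. Shrinking the supports again, we get $\nu(z)=\nu(x)$. By the choice of $\Phi_{v_2}$, the point $z$ lies in $X(k)$, is elliptic, and lifts to $Y(k_{v_2})$. On the fiber $\nu^{-1}(\nu(x))$ the function $\varphi$ is bounded and has compact support.

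\emph{Step 2: integration of the summation formula.} Apply Proposition \ref{prop:sum} to the translate of $\otimes_u\Phi_u$ by $g$, and integrate over $g\in[G^1]:=G^1(k)\backslash G^1(\A_k)$. Only elliptic points occur on either side. So both integrals converge absolutely by Proposition \ref{prop:AC}.

On the left, the contribution of an orbit $G^1(k)z$ is the integral of $\Phi_{v_1}$ against a $G^1(F)$-invariant measure on $G^1(F)z$. It is a multiple of $I(z,\Phi)=0$. Therefore
\begin{align}\label{vanish}
\int_{[G^1]}\sum_{z\in X(k)}\varphi(g^{-1}z)\,dg=0.
\end{align}

By Lemma \ref{lem:surj}, the same argument applies if, at finitely many $u\notin\mathsf S$, we replace $\cG\Phi_u$ by the characteristic function of any compact open subset of $V_f(\OO_u)$. The orbit $G^1(k_u)x$ is open in the fiber of $\nu$. By dominated convergence, \eqref{vanish} thus remains true when the sum is restricted to those $z$ with
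\begin{align}\label{local}
z\in G^1(k_u)x\quad\text{for all }u\nmid v_0.
\end{align}

\emph{Step 3: passage to $Y$.} Suppose that $z$ satisfies \eqref{local} and contributes to \eqref{vanish}. The fiber of $Y\to X$ over $z$ is a $\pi_0(S)$-torsor, trivial at almost all places. Over $kK_0$ the group $\pi_0(S)$ is constant, so by Chebotarev's theorem all points of this fiber are defined over $kK_0$. One of them is defined over $k_{v_2}$, and hence over $k$ by (b). So $z$ has exactly $|\pi_0(S)(k)|$ lifts to $Y(k)$. By (c), they lie in
$$
Y':=\{y\in Y(k):y\in G^1(k_u)y_0\text{ for all }u\nmid v_0\}.
$$
Conversely, the image of a point of $Y'$ satisfies \eqref{local}. Viewing $\varphi$ as a function on $Y(\A_k)$, we conclude that
\begin{align}\label{vanishY}
\int_{[G^1]}\sum_{y\in Y'}\varphi(g^{-1}y)\,dg=0.
\end{align}

\emph{Step 4: unfolding.} We evaluate \eqref{vanishY} by Tamagawa numbers, as in \cite{BR}. Give $Y(\A_k)$ the Tamagawa measure, with the convergence factors determined by $H$. If $H_y$ is the stabilizer of $y$, the orbit $G^1(k)y$ contributes
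$$
\tau(H_y)\int_{G^1(\A_k)y}\varphi.
$$
By Lang's theorem, each $y\in Y'$ lies in the adelic orbit of $y_0$ away from $v_0$. So the last integral equals $C\,\theta(a_1)\cdots\theta(a_m)$, where $a_i\in A$ is the class of $y$ at $v_i$ and $C>0$ is independent of $y$.

Both $C$ and the volume of $H(k)\backslash H(\A_k)$ are finite. This follows from Proposition \ref{prop:AC} on replacing each $\cG\Phi_{v_i}$ by the characteristic function of a small neighborhood of $x$. In particular $H$ has no nontrivial $k$-rational characters.

The tuples $(a_i)$ that occur are exactly those with sum zero. The number of rational orbits with the same local classes as $y$ is $|\ker^1(k,H_y)|$. By \eqref{tamagawa}, every tuple therefore has the same total weight, and \eqref{vanishY} becomes
$$
0=|A|\sum_{a_1+\dots+a_m=0}\theta(a_1)\cdots\theta(a_m)=\sum_{\kappa\in\widehat A}\widehat\theta(\kappa)^m,
$$
where $\widehat\theta(\kappa):=\sum_a\theta(a)\kappa(a)$.

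This holds for every positive multiple $m$ of $2[K_0:k_0]$. Thus all power sums of the numbers $\widehat\theta(\kappa)^{2[K_0:k_0]}$ vanish. By Newton's identities $\widehat\theta=0$, and so $\theta=0$.\qed

\section{Absolute convergence}\label{sec:AC}

Let $G$ and $V$ be defined over a number field $k$. For regular spaces, general convergence theorems are due to Saito \cite{Sai} and to Finis and Lapid \cite{FL}. As in \cite{FL}, we use reduction theory and subspaces that meet the open orbit. We need only the following statement, which does not require regularity.

\begin{prop}\label{prop:AC}
For $\Phi\in\cS(V(\A_k))$ the integral
$$
\int_{[G^1]}\ \sum_{z\in V^\circ(k)\ \mathrm{elliptic}}|\Phi(g^{-1}z)|\,dg
$$
is finite.
\end{prop}

\begin{proof}
Fix a maximal $k$-split torus of $G^1$. Let $\mathfrak a$ be its real cocharacter space and let $\mathfrak a^+$ be a closed Weyl chamber. For $\mu\in\mathfrak a$, embed $e^\mu$ diagonally at the infinite places. Put $d:=[k:\QQ]$. By reduction theory there is a compact set $\mathcal K\subset G^1(\A_k)$ such that the integral is at most a constant times
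$$
\int_{\mathfrak a^+}e^{-d\tr(\mu|\fg^{>0})}\sum_{z\ \mathrm{elliptic}}\ \sup_{g\in\mathcal K}|\Phi(g^{-1}e^{-\mu}z)|\,d\mu,
$$
where the grading is the one defined by $\mu$. The points $z$ that contribute lie in a fixed lattice, which we may take to be a direct sum of lattices in the weight spaces of $V$. For every $M$, the supremum is $O((1+\|e^{-\mu}z\|)^{-2M})$.

Group the points $z$ according to the set $\Xi$ of weights $\alpha$ with $z_\alpha\neq0$, and put
$$
m_\Xi(\mu):=\max\big(0,\max_{\alpha\in\Xi}(-\alpha(\mu))\big).
$$
Then $1+\|e^{-\mu}z\|\gg e^{m_\Xi(\mu)}$. For large $M$, the sum of $(1+\|e^{-\mu}z\|)^{-M}$ over the whole lattice is $O(e^{d\tr(\mu|V^{>0})})$. The traces of $\mu$ on $V$ and on $\fg$ are zero. So the contribution of $\Xi$ is at most a constant times
\begin{align}\label{cone}
\int_{\mathfrak a^+}e^{-d\rho(\mu)-Mm_\Xi(\mu)}d\mu,
\end{align}
with $\rho$ as in \eqref{rho}.

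Suppose that $\Xi$ comes from an elliptic point $z$. If $\lambda$ is a nonzero integral point of the rational polyhedral cone $\{m_\Xi=0\}\cap\mathfrak a^+$, then $z\in V^{\geq0}$. So $\lambda$ is not \'etale, and $\rho(\lambda)>0$ by Lemma \ref{lem:rho}. The function $\rho$ is linear on the cones of a rational subdivision. It is therefore positive on all nonzero points of this cone. By compactness of the unit sphere, $d\rho(\mu)+Mm_\Xi(\mu)\gg\|\mu\|$ on $\mathfrak a^+$ once $M$ is large. Hence \eqref{cone} converges.
\end{proof}

\section{Descent}\label{sec:descent}

We return to the $p$-adic field $F$. Let $h$ be a relative invariant divisible by $f$. Let $\lambda$ be an \'etale cocharacter of $G$ over $F$ with $h|_{V^0}\neq0$. Then $h(y)=h(y^0)$ on $V^{\geq0}$, and the same is true of each factor of $h$. The prehomogeneous space $(L,V^0)$ has the relative invariants
$$
f^0:=f|_{V^0},\qquad h^0:=J\cdot h|_{V^0}.
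$$
Let $\cG^0$ be the transform attached to $(L,V^0,f^0)$. For a function $\varphi$ on $V(F)$ or $V_f(F)$, put
$$
R\varphi(y):=\int_{V^{>0}(F)}\varphi(y+z)\,dz\qquad(y\in V^0(F)).
$$
Define $R$ on $V^\vee$ in the same way. Since $V^{\vee,>0}=(V^{\geq0})^\perp$, the function $R\widehat\Phi$ is the Fourier transform of $R\Phi$, for suitable Haar measures.

\begin{lem}\label{lem:commute}
There is a positive function $e\in\cI(f^0)$ such that $\cG^0(R\Phi)=e\cdot R(\cG\Phi)$ for all $\Phi\in\cS(V(F))$.
\end{lem}

\begin{proof}
The maps $d\log f$ and $d\log f^\vee$ preserve $\lambda$-fixed points. Hence the invariant dual to $f^0$ is the restriction of $f^\vee$, and the closed orbit of $f^0$ is $B\cap V^0$. Fix an $F$-point $b^0$ of this orbit. The spaces that Theorem \ref{thm:Gy} attaches to $b^0$ and $f^0$ are the $\lambda$-fixed parts $N^0\subset N_{b^0}$ and $N^{\vee0}\subset N^\vee_{b^0}$.

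Let $D:=B\cap(b^0+V^{>0})$. For $b\in D$, the operator $\lambda(t)\pr_b\lambda(t)^{-1}=\pr_{\lambda(t)b}$ tends to $\pr_{b^0}$ as $t\to0$. So $\pr_b$ preserves the filtration of $V$ and induces $\pr_{b^0}$ on the associated graded space. Consequently
$$
N_b^{>0}:=N_b\cap V^{>0}\ \subset\ N_b^{\geq0}:=N_b\cap V^{\geq0}
$$
are subbundles over $D$ with quotient $N^0$. The analogous subbundles $N_b^{\vee,\geq0}$ and $N_b^{\vee,>0}$ are their respective annihilators in $N_b^\vee$.

The total spaces of $N^{\geq0}$ and $N^{\vee,\geq0}$ over $D$ are the affine spaces
$$
b^0+N^0+V^{>0}\quad\text{and}\quad\iota b^0+N^{\vee0}+V^{\vee,>0}.
$$
In particular $D$ is a smooth retract of an affine space. Its line bundles are trivial and its units are constant. Choose nowhere vanishing volume forms on $D$ and on the bundles $N^{>0}$ and $N^{\vee,>0}$. Together with Haar measures on $N^0$ and $N^{\vee0}$, they give Haar measures on the two affine spaces above.

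By \eqref{fiberwise} and Fourier inversion, for $b\in D(F)$ and $\eta^0\in N^{\vee0}(F)$ we have
$$
\int_{\eta^0+N_b^{\vee,>0}}\widehat\Phi(\iota b+\eta)\,d\eta
=C\int_{N^0}\Big(\int_{n^0+N_b^{>0}}\cG\Phi(b+n)\,dn\Big)\psi(\langle n^0,\eta^0\rangle)\,dn^0.
$$
Here the cosets denote fibers of the quotient maps. The constant $C>0$ is independent of $b$, because $C^2$ is a constant times the absolute value of a unit on $D$. Integrate over $D(F)$; all supports are compact by Lemma \ref{lem:bound}. We find that $\eta^0\mapsto R\widehat\Phi(\iota b^0+\eta^0)$ is a positive multiple of the Fourier transform of $n^0\mapsto R(\cG\Phi)(b^0+n^0)$.

Comparing this with \eqref{fiberwise} for $V^0$ gives the asserted identity, with $e$ depending only on $b^0$. Translation of $\Phi$ by $L(F)$ has the same effect on $\cG^0(R\Phi)$ and $R(\cG\Phi)$, and by Lemma \ref{lem:surj} the latter can be made nonzero at any given point. So $e$ is $L(F)$-invariant.
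\end{proof}

For $c^0\in\cI(h^0)$, define a $G(F)$-invariant function on $V^\circ(F)$ by
\begin{align}\label{Ind}
\Ind c^0(x):=\sum_{[g,y]\in\pi^{-1}(x)(F)}c^0(y^0),
\end{align}
where the representatives $g,y$ are taken to be $F$-rational. We identify $\cI(h)$ with its restriction to $V^\circ(F)$.

\begin{lem}\label{lem:Ind}\
\begin{enumerate}
\item If $h$ is full, then $\Ind\cI(h^0)\subset\cI(h)$. This subspace contains $1_{G(F)x}$ for every $x\in V^\circ(F)\cap V^{\geq0}(F)$.
\item If $\pi$ is birational, then $\Ind\cI(h^0)=\cI(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V'\subset\widetilde V$ be the open set where $h^0(y^0)\neq0$. The map $\pi:V'\to V_h$ is \'etale.

(1) The inclusion follows from Lemma \ref{lem:I}(2). The complement of the open orbit in $V'$ has codimension at least $2$. It follows that $h^0$ is full, and that $(x^0+V^{>0})\cap V^\circ$ is $2$-connected. The latter is a homogeneous space of $L_{x^0}U$. By Lemma \ref{lem:I}(2), the function $c^0:=1_{L(F)x^0}$ belongs to $\cI(h^0)$. By Lemma \ref{lem:transitive}, the $F$-points $[g,y]$ of $\pi^{-1}(V^\circ)$ with $c^0(y^0)=1$ form a single $G(F)$-orbit. So $\Ind c^0$ is a positive multiple of $1_{G(F)x}$.

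(2) Since $\pi$ is proper and birational, it identifies $V'$ with an open subset of $V_h$ whose complement has codimension at least $2$. If $c\in\cI(h)$ and $y\in V^{\geq0}(F)\cap V_h(F)$, then $c(y)=c(\lambda(t)y)=c(y^0)$ for small $t$. Hence $c$ is induced from its restriction to $V^0_{h^0}(F)$. It remains to show that every $c^0\in\cI(h^0)$ is such a restriction.

Let $B'$ be the closed $L$-orbit in $V^0_{h^0}$, and put $W:=GB'\subset V'$. By Theorem \ref{thm:Gy} for $h^0$, both $V'$ and $W$ fiber over the homogeneous space $G\times^PB'$, where $P$ acts on $B'$ through $L$. The fibers are affine spaces in the first case and $U$-orbits in the second. So $W\to V'$ is a homotopy equivalence on complex points.

Both varieties also fiber over $B_h$. The fibers of $V'\to B_h$ are $2$-connected, and hence so are those of $W\to B_h$. By Lemma \ref{lem:transitive}, the map
$$
G(F)\backslash W(F)\longrightarrow G(F)\backslash B_h(F)
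$$
is injective. Thus the invariant function $[g,y]\mapsto c^0(y^0)$ agrees on $W(F)$ with some $c\in\cI(h)$. In particular $c$ and $c^0$ agree on $B'(F)$. By Lemma \ref{lem:I}(1), they agree on $V^0_{h^0}(F)$.
\end{proof}

Let $\chi$ be a positive weight for $h$, and write $\chi(gx)=\chi(g)\chi(x)$ for $g\in G(F)$. Up to a constant,
$$
\chi^0:=|J|\cdot\chi|_{V^0}
$$
is a positive weight for $h^0$. Choose a compact open subgroup $K$ with $G(F)=KP(F)$, and put
$$
\varphi_P:=R\Big(\int_K\chi(g)\varphi(g\,\cdot)\,dg\Big).
$$
Pull back an integral over $V(F)$ along $\pi$, whose Jacobian is $J$. For a suitable Haar measure on $K$ we obtain
\begin{align}\label{unfold}
Z(\varphi,\Ind c^0,\chi,s)=Z(\varphi_P,c^0,\chi^0,s).
\end{align}
This is valid for $\varphi=\cG\Phi$ when $\re(s)\ll0$, and for $\varphi=\Phi$ as an identity of rational functions. By Lemma \ref{lem:commute},
\begin{align}\label{GP}
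(\cG\Phi)_P=e^{-1}\cG^0(\Phi_P).
\end{align}

\section{The functional equation}\label{sec:FE}

We first treat the case to which Theorem \ref{thm:kernel} applies.

\begin{prop}\label{prop:elliptic}
Theorem \ref{thm:G} holds if $h$ is full and $c$ is the characteristic function of an elliptic $G(F)$-orbit $C_0\subset V^\circ(F)$.
\end{prop}

\begin{proof}
Let $h_1,\dots,h_n$ be the irreducible factors of $h$. Their characters define a homomorphism $\phi:G(F)\to(F^\times)^n$, whose image $\Lambda$ is open and of finite index. Choose a point $x_C$ in each $G(F)$-orbit $C\subset V^\circ(F)$. The map $x\mapsto(h_a(x)/h_a(x_C))_a$ is a submersion of $C$ onto $\Lambda$. For a quasi-character $\omega$ of $\Lambda$, let $Z_C(\varphi,\omega)$ be the integral over $C$ of $\varphi$ times the pullback of $\omega$.

Let $G(F)$ act on functions by $(g\varphi)(x):=|\det(g|V)|^{-1}\varphi(g^{-1}x)$. This action commutes with $\cG$, and
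\begin{align}\label{equivariance}
Z_C(g\varphi,\omega)=\omega(\phi(g))Z_C(\varphi,\omega).
\end{align}

We claim that if $Z_C(\Phi,\cdot)=0$ for all $C$, then $Z_{C_0}(\cG\Phi,\omega)=0$ wherever it converges absolutely. Put $\mathcal Q:=G^1(F)\backslash V^\circ(F)$. The group $G(F)$ acts on $\mathcal Q$ through an abelian quotient, with finitely many orbits. The space $\mathcal Q$ is a finite covering of an open and closed subset of $\nu(V^\circ)(F)$. Since $h$ is full, the components of $\phi$ generate the group of $F$-rational characters of $\cT$. Hence $(h_a)_a:\mathcal Q\to(F^\times)^n$ is proper.

Let $K$ be a compact open subgroup fixing $\Phi$. By the last paragraph, $\ker\phi$ acts on $K\backslash\mathcal Q$ through a finite group. Let $\Phi'$ be the average of the $g\Phi$ over representatives $g\in\ker\phi$ of this finite group. The image of the measure $\Phi'dx$ on $\mathcal Q$ is invariant under $K\cdot\ker\phi$. On each $G(F)$-orbit it is therefore determined by its image on $\Lambda$, which is zero by Mellin inversion. Thus all orbital integrals of $\Phi'$ vanish. By Theorem \ref{thm:kernel} and \eqref{equivariance},
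$$
Z_{C_0}(\cG\Phi,\omega)=Z_{C_0}(\cG\Phi',\omega)=0.
$$
This proves the claim.

Let $\omega_s$ be the quasi-character of $\Lambda$ defined by $\chi|f|^s$, and let $\mathfrak X$ be the complex torus of quasi-characters that contains the $\omega_s$. For each $C$ choose $\Phi_C\in C_c^\infty(C)$ such that $Z_C(\Phi_C,\cdot)$ is the characteristic function of $\mathfrak X$.

Now let $\Phi$ be arbitrary. Let $D\in\CC[\mathfrak X]$ be the least common denominator of the rational functions $Z_C(\Phi,\cdot)$ on $\mathfrak X$, and put $D_C:=D\,Z_C(\Phi,\cdot)$. These rational functions are holomorphic at $\omega_0$, so $D(\omega_0)\neq0$. It follows that $D(\omega_s)\neq0$ for $\re(s)\ll0$.

Let $K$ be a compact open subgroup fixing $\Phi$ and the $\Phi_C$. The group algebra of $\Lambda/\phi(K)$ is the ring of regular functions on a finite union of tori, one of which is $\mathfrak X$. So there are elements $\delta,\delta_C\in\CC[G(F)]$ that act in \eqref{equivariance} by $D,D_C$ on $\mathfrak X$, and by zero on the other tori of this union. The claim applies to $\delta\Phi-\sum_C\delta_C\Phi_C$. Dividing the resulting identity by $D(\omega_s)$, we get
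$$
Z_{C_0}(\cG\Phi,\omega_s)=\sum_CZ_{C_0}(\cG\Phi_C,\omega_s)\,Z_C(\Phi,\omega_s)
$$
for $\re(s)\ll0$. The coefficients do not depend on $\Phi$, and $1_C\in\cI(h)$ by Lemma \ref{lem:I}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:G}]
We argue by induction on $\dim V$, for all $G$, $f$, $h$ and $\chi$ at once.

If $h$ is not full, let $\lambda$ be given by Lemma \ref{lem:Kempf}. If $h$ is full, we may assume by linearity that $c=1_{G(F)x}$ with $x\in V^\circ(F)$. By Proposition \ref{prop:elliptic} we may also assume that $x$ is not elliptic. Let $\lambda$ then be a nontrivial \'etale cocharacter of $G^1$ over $F$ with $x\in V^{\geq0}$. It fixes $h$, so $h(x^0)=h(x)\neq0$. Also $V^{<0}\cong\fg^{<0}\neq0$.

In both cases $\dim V^0<\dim V$. By Lemma \ref{lem:Ind}, $\Ind\cI(h^0)\subset\cI(h)$, and $c=\Ind c^0$ for some $c^0\in\cI(h^0)$. Using \eqref{unfold}, \eqref{GP} and the induction hypothesis, we find $c_j^0\in\cI(h^0)$ and $\gamma_j$ such that, for $\re(s)\ll0$,
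\begin{align*}
Z(\cG\Phi,c,\chi,s)&=Z(\cG^0(\Phi_P),e^{-1}c^0,\chi^0,s)\\
&=\sum_j\gamma_j(s)Z(\Phi_P,c_j^0,\chi^0,s)=\sum_j\gamma_j(s)Z(\Phi,\Ind c_j^0,\chi,s).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Fix one torus of tuples $\chi$. Let $\Phi_j$ be the characteristic function of a ball in $\Omega_j$ so small that $Z_j(\Phi_j,\chi)$ has no zeros on this torus. Put
$$
\Gamma_{ij}(\chi):=Z_i^\vee(\widehat\Phi_j,\chi^{-1})/Z_j(\Phi_j,\chi).
$$

By Lemma \ref{lem:I}(1), the functions $1_{\Omega_j}$ form a basis of $\cI(f)$. So Theorem \ref{thm:G} with $h=f$, together with \eqref{dualzeta}, gives
$$
Z_i^\vee(\widehat\Phi,\chi_s^{-1})=\sum_j\gamma_{ij}(s)Z_j(\Phi,\chi_s)
$$
for positive $\chi$ and $\re(s)\ll0$. Taking $\Phi=\Phi_j$ shows that $\gamma_{ij}(s)=\Gamma_{ij}(\chi_s)$. Thus the identity of Theorem \ref{thm:main} holds on each curve $s\mapsto\chi_s$ through a positive $\chi$. The positive $\chi$ form an open subset of the torus, so the identity holds everywhere.

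Now let $\widehat\Phi$ be the characteristic function of a small ball centered at a point of $B_i^\vee$. The vector $(Z^\vee_{i'}(\widehat\Phi,\chi^{-1}))_{i'}$ is then a nowhere vanishing multiple of the $i$th standard basis vector. Hence $\Gamma$ is invertible as a matrix of rational functions, and so is its restriction to each of the curves above. This proves the theorem.

The curve $(\omega^{m_a}|\cdot|^{m_as})_a$ passes through positive tuples. Inverting $\Gamma$ on it and summing over $j$ gives the corollary.
\end{proof}

\section*{List of symbols}

\begin{longtable}{l l r}
$B$, $B^\vee$ & closed orbits in $V_f$ and $V^\vee_{f^\vee}$ & Theorem \ref{thm:Gy}\\
$\beta$, $\beta^\vee$, $\iota$ & bundle projections, isomorphism $B\to B^\vee$ & Theorem \ref{thm:Gy}\\
$G^1$, $\nu$, $\cT$ & simply connected group, quotient map, torus & \S\ref{sec:orbits}\\
$\cG$ & transform attached to $f$ & \eqref{G}\\
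$I(x,\varphi)$ & orbital integral & \eqref{orbital}\\
$\cI(h)$ & invariant locally constant functions & \S\ref{sec:intro}\\
$\Ind$ & induction from $V^0$ & \eqref{Ind}\\
$J$, $\pi$ & Jacobian and map attached to $\lambda$ & \S\ref{ssec:etale}\\
$\rho$ & piecewise linear function of $\lambda$ & \eqref{rho}\\
$\sigma_{a,a'}$ & scaling of base and fiber & \eqref{sigma}\\
$T_b$, $N_b$, $N_b^\vee$ & tangent space and fibers & Theorem \ref{thm:Gy}\\
$V^\circ$ & open orbit & \S\ref{sec:intro}\\
$Z_j$, $Z_i^\vee$, $Z$ & zeta integrals & \eqref{zeta}, \eqref{Z}
\end{longtable}

\end{document}
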